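\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\mR}{\mathbb R}
\newcommand{\mC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\se}{\mathsf e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\vep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
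\DeclareMathOperator{\im}{Im}

\title{Modulational instability of steep Stokes waves at every depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Small Stokes waves on water of dimensionless depth $\kappa<1.362\ldots$ are
modulationally stable under longitudinal perturbations. We prove that this
threshold disappears at large amplitude. For every $\kappa>0$, the branch of
Stokes waves of depth $\kappa$ contains modulationally unstable waves
arbitrarily close to its extreme end. If $\kappa$ avoids a set which is finite
or a sequence tending to zero, then Whitham's modulation system has non-real
characteristic speeds on open arcs accumulating at that end, and the waves on
these arcs are Benjamin--Feir unstable. Below the threshold, this instability
had been observed numerically. The proof converts the growth of a Morse index
along the branch into a collision of characteristic speeds, and uses no
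numerical computation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns long-wave perturbations of large periodic gravity waves on a
two-dimensional irrotational fluid above a flat bed. With gravity equal to one,
the surface $\eta(t,x)$ and the velocity potential $\phi$ obey
\begin{equation}\label{euler}
\begin{cases}
\Delta\phi=0 &\text{in } 0<y<\eta,\\
\phi_y=0 &\text{on } y=0,\\
\eta_t+\phi_x\eta_x=\phi_y,\qquad
\phi_t+\frac12|\nabla\phi|^2+\eta=R &\text{on } y=\eta,
\end{cases}
\end{equation}
where $R$ is a constant. For a steady solution we write
$(u,v)=\nabla\phi=(\psi_y,-\psi_x)$, with $\psi=0$ on the surface and $\psi=-Q$
on the bed. The speed is $q=|\nabla\phi|$ and the pressure is $P=R-y-q^2/2$.

A \emph{Stokes wave} is a smooth steady solution with $u>0$ up to the boundary,
whose profile is even, $L$-periodic and satisfies $\eta'<0$ on $(0,L/2)$. We
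attach to it the quantities
\[
\Phi=\int_0^L u(x,0)\dd x,\quad M=\int_0^L\eta\dd x,\quad
c=\frac\Phi L,\quad d=\frac ML,\quad k=\frac{2\pi}L,\quad
S=\int_0^{\eta}(P+u^2)\dd y .
\]
The flow force $S$ does not depend on $x$. The equations are invariant under the
scaling that multiplies lengths by $a$ and velocities by $\sqrt a$. Two invariants
of this scaling are
\[
\kappa=kd,\qquad \nu=\frac{2\pi}{\Phi}\,q(0,\eta(0))^3 .
\]
We call $\kappa$ the \emph{depth} of the wave. The limit $\nu\to0$ leads to the
extreme waves, which have a stagnation point and a corner at the crest.

Let $\hat\eta$ be a perturbation of the surface, and $f$ the trace on the
undisturbed surface of the perturbation of the potential. The linearization of
\eqref{euler} at a Stokes wave is
\begin{equation}\label{lin}
\p_t\binom{\hat\eta}{f}=\cL\binom{\hat\eta}{f},\qquad
\cL=\begin{pmatrix}-\p_x(u\,\cdot)&G\\-\fa&-u\p_x\end{pmatrix}.
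\end{equation}
Here $G$ is the Dirichlet--Neumann operator, and $u$ and $\fa=-P_y>0$ are
evaluated on the surface. The Bloch operators $\cL_\xi=e^{-\ii\xi x}\cL e^{\ii\xi x}$
act on $L$-periodic functions in $L^2\times H^{1/2}$ and have compact resolvent.
Their eigenvalues belong to the spectrum of $\cL$ on the line. The wave is
\emph{modulationally unstable} if there are $\xi_n\to0$ and eigenvalues
$\lambda_n\to0$ of $\cL_{\xi_n}$ with $\re\lambda_n>0$.

The Stokes waves form a three-dimensional manifold
(Proposition~\ref{prop:regular}), and a Galilean boost with speed $\sigma$ adds a
fourth parameter. Whitham's modulation system \cite{Whitham} for these four
parameters is
\begin{equation}\label{whitham}
\p_t\begin{pmatrix}k\\c+\sigma\\d\\Q+\sigma d\end{pmatrix}
+\p_x\begin{pmatrix}\sigma k\\R+\sigma c+\sigma^2/2\\Q+\sigma d\\
S+2\sigma Q+\sigma^2d\end{pmatrix}=0 .
\end{equation}
The first two lines are compatibility conditions for the phase and the potential.
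The last two are the averaged conservation laws of mass and momentum. We always
evaluate the characteristic speeds of \eqref{whitham} at $\sigma=0$.

\subsection{Main results}

A \emph{branch of depth $\kappa$} is a curve $(\cW_\tau)_{\tau>0}$ of Stokes waves
of depth $\kappa$, continuous in the $C^\infty$ topology, along which $\nu\to0$ as
$\tau\to\infty$. For every $\kappa>0$ there is such a branch issuing from the flat
state. This is a standard fact, recalled in Appendix~\ref{app:steady}.

\begin{thm}\label{thm:main}
There is a set $\cK\subset(0,\infty)$, either finite or a sequence tending to
zero, such that the following holds for every $\kappa>0$ and every branch
$(\cW_\tau)$ of depth $\kappa$.
\begin{enumerate}
\item There are arbitrarily large $\tau$ for which $\cW_\tau$ is modulationally
unstable in the following strong sense. For some $C>0$ and $\gamma\in(0,1)$ and
all small $\xi\ne0$, the operator $\cL_\xi$ has an eigenvalue $\lambda(\xi)$ with
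\[
\lim_{\xi\to0}\lambda(\xi)=0,\qquad \re\lambda(\xi)\ge C^{-1}|\xi|^{\gamma}.
\]
\item If $\kappa\notin\cK$, there is an open and unbounded set of $\tau$ for which
\eqref{whitham} has a characteristic speed $s$ at $\cW_\tau$ with $\im s>0$, and
$\cL_\xi$ has an eigenvalue
\[
\lambda(\xi)=-\ii s\xi+o(\xi)\qquad\text{as }\xi\to0^+ .
\]
\end{enumerate}
\end{thm}

\begin{rmk}
Part (2) is the Benjamin--Feir instability in its usual form: the modulation
system is not hyperbolic, and the growth rate is linear in the Floquet exponent.
For small waves it occurs only when $\kappa\ge\kappa_{\rm BF}=1.362\ldots$
\cite{BMP-finite,BMP-critical}. By the theorem, it occurs for steep waves in
arbitrarily shallow water, and at all but finitely many depths in any interval
$[\kappa_0,\infty)$ with $\kappa_0>0$.
\end{rmk}

\begin{rmk}
The set $\cK$ is defined in Section~\ref{sec:exceptional} in terms of the extreme
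waves. We do not prove that it is empty, and for $\kappa\in\cK$ we obtain only
part (1). The proof also gives no value for the steepness at which the
instability first appears.
\end{rmk}

\subsection{Background on the stability of Stokes waves}

The modulational instability of deep-water waves was found by Benjamin and Feir
\cite{BF}, and the threshold $\kappa_{\rm BF}$ by Benjamin \cite{Benjamin67} and
Whitham \cite{Whitham}. For small waves, the instability was proved by Bridges and
Mielke \cite{BM} in finite depth and by Nguyen and Strauss \cite{NS} in infinite
depth; see also \cite{HY}. Berti, Maspero and Ventura
\cite{BMP-finite,BMP-critical} determined the four eigenvalues near the origin.
They proved in particular that these stay on the imaginary axis when
$\kappa<\kappa_{\rm BF}$. Surface tension and constant vorticity are treated in
\cite{SW} and \cite{FS}, among other works. All these results are perturbative in
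the amplitude.

Three recent papers address large waves. Rodrigues, Sun and Yang \cite{RSY} prove
that generic finite-depth Stokes waves of any amplitude are spectrally unstable.
Their unstable spectrum lies at high frequency. Li and Yang \cite{LY} describe the
fastest growing modes of near-extreme waves in deep water, whose eigenvalues tend
to infinity. Dyachenko, Marangell and Pelinovsky \cite{DMP} give criteria and
normal forms for bifurcations of the spectrum near the origin, again in deep
water. These results do not decide whether a wave of depth
$\kappa<\kappa_{\rm BF}$ can be modulationally unstable.

The closest work is the numerical study of Byrnes, Deconinck, Dyachenko and
Semenova \cite{BDDS}, with case studies at $\kappa=10$, $1.5$, $1$ and $0.5$. They
find the Benjamin--Feir instability at each of these depths, and report signs that
the spectral bifurcations recur as the extreme wave is approached.
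Theorem~\ref{thm:main} proves the occurrence of this instability, arbitrarily far
along the branch, for all $\kappa\notin\cK$. We know of no earlier proof of
longitudinal modulational instability in shallow water. The link between the
Benjamin--Feir transition and coalescing characteristics of a Hermitian pencil is
discussed by Bridges and Ratliff \cite{BR}.

\subsection{Main contributions and strategy of proof}

At large amplitude the coefficients of \eqref{whitham} are not known, so we cannot
evaluate a stability index. The argument is instead one of continuity along the
branch, in three steps.

First, we write the spectral problem as a self-adjoint pencil. Its kernel at the
origin contains two exact symmetry modes. Reversibility removes the first-order
terms on their span, so a singular rescaling extends analytically to zero Floquet
exponent. Rescaling along the exact kernel is a device of Sun and Wahl\'en
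\cite{SW}, and Fan and Sun \cite{FS} base it on reversibility; both papers treat
small waves. We apply it without reducing to a matrix, because the multiplicity
of the zero eigenvalue is not controlled along the branch. The result is a family
$\cM_\tau(\vt)$ of self-adjoint operators, bounded below, which can be singular
only when $\tan\vt$ is a characteristic speed.

Second, the Morse index of $\cM_\tau(\vt)$ tends to infinity with $\tau$. The
mechanism is that of Plotnikov \cite{Plotnikov}; see also \cite{BDT}. Hence there
is a first $\tau$ at which the graph of the $j$th eigenvalue, as a function of
$\vt$, touches zero from above. If this eigenvalue is simple, it is analytic in
$\vt$, and just before the contact it has non-real zeros.

Third, we must exclude a conical contact of two eigenvalues. This is the main
difficulty. A sequence of such contacts would produce a characteristic vector of
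\eqref{whitham} tangent to the family of extreme waves. We show that the extreme
waves lie on analytic curves, each of which reaches infinite depth. An explicit
computation rules out such a vector at large depth, and analyticity then rules it
out away from a discrete set. The nondegeneracy needed here comes from a
nodal-domain argument. Arguments of this kind appear in other settings, for
instance in \cite{FL} and, near an extreme crest, in \cite{Convex}.

\subsection{Notation}
The mean over a period in $x$ is $\av{\cdot}$, and $\eta_B=\eta(L/2)$ is the height
of the trough. The symbol $\delta$ denotes a first variation. The constant $C$ may
change from line to line, and $X\asymp Y$ means $C^{-1}Y\le X\le CY$.

\section{Preliminaries on steady waves}

\subsection{Nekrasov's equation}
We recall the classical conformal formulation \cite{KN,AFT}. Scale the wave so that
$\Phi=2\pi$, put $h=Q$, and use $\zeta=\alpha+\ii\beta=\phi+\ii\psi$ as a
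coordinate in the strip $-h<\beta<0$. Write $u-\ii v=e^{\omega}$ with
$\omega=\log q+\ii\theta$. On $\beta=0$, the odd function $\theta$ and $W=q^3$
satisfy
\begin{equation}\label{nek}
\theta=K_h\Big[\frac{\sin\theta}{W}\Big],\qquad
W(\alpha)=\nu+3\int_0^\alpha\sin\theta,\qquad
K_h\sin n\alpha=\frac{\tanh nh}{n}\sin n\alpha .
\end{equation}
By a \emph{solution} of \eqref{nek} we mean one with $\nu\ge0$, $\theta\not\equiv0$,
and $0\le\theta\le\pi/2$ and $\inf W/\alpha>0$ on $(0,\pi)$. The wave is recovered
from
\begin{equation}\label{recon}
Z(\zeta)=x+\ii(y-R)=-\frac\ii2\nu^{2/3}+\int_0^\zeta e^{-\omega}.
\end{equation}
Up to scaling, the solutions with $\nu>0$ are the Stokes waves. Those with $\nu=0$
are called \emph{extreme waves}.

On the surface, $Y=y-R=-W^{2/3}/2$ and $x_\alpha=W^{-1/3}\cos\theta$. Let $Y_n$ be
the Fourier coefficients of $Y$ in $\alpha$. The relation $x_\alpha=y_\beta$ gives
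\begin{equation}\label{impulse}
I:=cd-Q=c\big(\av Y-Y_0\big)=c^2\sum_{n\ne0}n\coth(nh)|Y_n|^2>0,\qquad \kappa=h+I .
\end{equation}

The next lemma collects facts that are essentially known. It is proved in
Appendix~\ref{app:steady}.

\begin{lem}\label{lem:compact}
Consider solutions of \eqref{nek} with $h_0\le h\le\infty$, where $h_0>0$.
\begin{enumerate}
\item One has $\nu<\tanh h$. On $(0,\pi]$ one has $W\ge C^{-1}\alpha$ and
$|\p_\alpha^j\theta|\le C_j\alpha^{-j}$, with constants depending only on $h_0$
and $j$.
\item On $(0,\pi)$ one has $0<\theta<\pi/2$. Moreover $\theta'(\pi)<0$, and
$\theta'(0)>0$ if $\nu>0$. The function $b:=W^{-1}\cos\theta-\theta'$ is positive,
and $\fa=bW\cos\theta$.
\item If $\nu=0$, then $\theta(r\alpha)\to\pi/6$ and
$r\,b(r\alpha)\to1/(\sqrt3\,\alpha)$ in $C^\infty_{\rm loc}(0,\infty)$ as $r\to0$.
\item Every sequence with $\nu_n\to0$ and $h_n\to h$ has a subsequence converging
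in $C^\infty_{\rm loc}(0,\pi]$ to an extreme wave. If all $\nu_n=0$, the
convergence is uniform on $(0,\pi]$.
\end{enumerate}
\end{lem}

Unless stated otherwise, $h$ is finite from now on.

\subsection{Integral quantities}
The identities in the next proof are classical; see \cite{BL,Benjamin95}.

\begin{lem}\label{lem:integrals}
Every Stokes wave and every extreme wave satisfies
\begin{equation}\label{local}
M=RL-\frac12\int_0^Lu(x,0)^2\dd x,\qquad
S=\int_0^{\eta_B}\Big(R-y+\frac12u(L/2,y)^2\Big)\dd y,
\end{equation}
and, with $H=\eta(0)-\eta_B$,
\begin{equation}\label{ineq}
2S\le Rd+\tfrac32cQ,\qquad 3c^2\le4R,\qquad h\le\kappa\le3h,\qquad \pi H/L\le h .
\end{equation}
\end{lem}

\begin{proof}
Integrating $(uv)_x+(v^2+P)_y=-1$ over a period gives $\av{P(\cdot,0)}=d$, which is
the first identity. The second is the definition of $S$ on the trough line.

Multiplying the same equation by $y$ gives
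$\av{\int_0^\eta(v^2+P)\dd y}=\av{\eta^2}/2$. We add $S$ and use $2P+q^2=2(R-y)$
to find
\begin{equation}\label{Sid}
S=2Rd-\tfrac32\av{\eta^2}.
\end{equation}
The integral of $q^2$ over a period cell is $Q\Phi$, so
$S\le Rd-\av{\eta^2}/2+cQ/2$. Eliminating $\av{\eta^2}$ gives the first inequality.

By the maximum principle, $q$ is largest at the trough, where $q^2=2(R-\eta_B)$.
Hence \eqref{local} gives $S\le2R\eta_B-\frac32\eta_B^2$. By \eqref{Sid} this reads
\[
\av{(\eta-\eta_B)(4R-3\eta-3\eta_B)}\le0 .
\]
Since $\eta\le R$, we get $R\le3\eta_B$. It follows that
$c^2\le\av{u(\cdot,0)^2}=2(R-d)\le4R/3$.

Finally $\av{u(\cdot,y)}=c$ for $y<\eta_B$, so $Q\Phi\ge L\eta_Bc^2$. This says
$h\ge k\eta_B$. The remaining inequalities follow from \eqref{impulse},
$d\le3\eta_B$ and $H\le2\eta_B$.
\end{proof}

\section{Analysis of the linearized steady problem}

Fix a Stokes wave or an extreme wave. Half a period corresponds to the rectangle
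$\cD=[0,\pi]\times[-h,0]$, with the crest at $A=(0,0)$ and the trough at
$B=(\pi,0)$. Its closed sides are the surface $\Sigma$, the bed $\Gamma_0$, and the
vertical sides $\Gamma_A\ni A$ and $\Gamma_B\ni B$. Near $A$ we write
$(\alpha,\beta)=r(\sin\vt,-\cos\vt)$.

The harmonic function $V=\psi_x=q\sin\theta$ satisfies $V_\beta=bV$ on $\Sigma$. It
vanishes on the other three sides and is positive elsewhere. By
Lemma~\ref{lem:compact}, near $A$,
\begin{equation}\label{Vsize}
V\asymp r\vt\quad\text{if }\nu>0,\qquad V\asymp r^{1/3}\vt\quad\text{if }\nu=0 .
\end{equation}
The first estimate always holds in the corresponding coordinates at $B$.

Along a family of waves, the variation $w$ of $\psi$ at fixed $(x,y-R)$ is harmonic
and satisfies
\begin{equation}\label{steady}
\begin{aligned}
w_\beta&=bw &&\text{on }\Sigma,&\qquad w&=u\,\delta R-\delta Q &&\text{on }\Gamma_0,\\
w_\alpha&=0 &&\text{on }\Gamma_A,& w_\alpha&=-\tfrac12\delta L\,V_\alpha &&\text{on }\Gamma_B .
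\end{aligned}
\end{equation}
The variation of $\eta-R$ is $-w/u$. Let $T$ be the space of real solutions
$\se=(\delta L,\delta Q,\delta R,w)$ of \eqref{steady} with $w$ harmonic, bounded,
and smooth on $\cD$ (on $\cD\setminus\{A\}$ if $\nu=0$). Put
\[
T^0=\{\se\in T:\ w=O(r)\text{ at }A\}.
\]
For a Stokes wave, this condition means $w(A)=0$. For $\se\in T^0$, scaled elliptic
estimates show that $w$ is Lipschitz on $\cD$. We define $\delta\Phi$, $\delta M$,
$\delta S$, and hence $\delta c$ and $\delta d$, by linearizing the definition of
$\Phi$ and \eqref{local}. These formulas involve $w$ only on $\Gamma_0\cup\Gamma_B$.

\subsection{Nodal properties}
If $\chi$ is Lipschitz and vanishes on $\Gamma_A\cup\Gamma_0\cup\Gamma_B$, then
\begin{equation}\label{picone}
\int_{\cD}|\nabla\chi|^2-\int_\Sigma b\chi^2\ \ge\ \int_\cD V^2|\nabla(\chi/V)|^2 .
\end{equation}
Indeed, integration by parts gives equality if $\chi$ vanishes near these sides.
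The general case follows by truncation and Fatou's lemma, since $b\le C/\alpha$.

\begin{lem}\label{lem:max}
Let $\se\in T^0$, and let $E$ be empty or a small arc $\{r=r_0\}$. Let $\Omega$ be a
component of $\{w\neq0\}\setminus E$ in $\cD$ that does not meet
$\Gamma_0\cup\Gamma_B$. Suprema over the empty set are taken to be zero.
\begin{enumerate}
\item[(a)] If $\Omega\cap\Sigma=\emptyset$, then $|w|\le\sup_E|w|$ on $\Omega$.
\item[(b)] If $\Omega\cap\Gamma_A=\emptyset$, then $|w|\le K V$ on $\Omega$, where
$K=\sup_E|w_\vt|\cdot\sup_E(\vt/V)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the maximum principle, after even reflection across $\Gamma_A$.

For (b), take a point of $E\cap\overline\Omega$. The function $w$ has a zero on the
closed subarc of $E$ joining it to $\Gamma_A$. Otherwise a nearby concentric arc
would lie in $\Omega$ and reach $\Gamma_A$. Hence $|w|\le KV$ on the relative
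boundary of $\Omega$, and $\chi=(|w|-KV)_+\mathbf 1_\Omega$ is admissible in
\eqref{picone}. Testing the equations for $w$ and $V$ with $\chi$ shows that the
left side of \eqref{picone} is zero. So $\chi$ is a multiple of $V$. If $\chi\ne0$,
then $w$ is a nonzero multiple of $V$ on $\cD$. This is impossible, since
$w_\alpha=0$ and $V_\alpha>0$ in the interior of $\Gamma_A$.
\end{proof}

The following local statement is proved in Appendix~\ref{app:corner}.

\begin{lem}\label{lem:corner}
Let $\se\in T$ with $w\not\equiv0$. If $\se\in T^0$, there are $\rho>1$, $r_j\to0$
and $N_j\ne0$ such that
\[
N_j^{-1}w(r_jr,\vt)\to r^\rho\cos\rho\vt\quad\text{in }
C^1_{\rm loc}\big((0,\infty)\times[0,\pi/2]\big).
\]
If $\se\notin T^0$, there are arbitrarily small arcs $\{r=r_0\}$ on which $w$ has no
zero.
\end{lem}

A \emph{crossing at $A$} is a path in $\cD\setminus\{A\}$ from $\Gamma_A$ to $\Sigma$
on which $w$ has no zero.

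\begin{prop}\label{prop:crossing}
An element of $T$ belongs to $T^0$ if and only if it has no crossing at $A$.
\end{prop}

\begin{proof}
An element outside $T^0$ has a crossing by Lemma~\ref{lem:corner}. Suppose that
$\se\in T^0$ has a crossing $\cC$. We may assume that $\cC$ is a simple arc in the
interior of $\cD$, except for its endpoints, and that these are not corners.
Changing the sign of $w$ and passing to a subsequence, we may take $N_j>0$.

Since $\rho>1$, there are $0<\vt_+<\vt_-<\pi/2$ with $\pm\cos\rho\vt_\pm>0$. Fix a
large $\Lambda$, then a large $j$, and put $E=\{r=r_j\}$. On the segment
$\{\vt=\vt_\pm,\ r_j\le r\le\Lambda r_j\}$ we have $\pm w>0$. Let $\Omega_\pm$ be the
component of $\{w\ne0\}\setminus E$ containing the outer end of this segment. At
that end,
\begin{equation}\label{growth}
|w|\ge C^{-1}N_j\Lambda^\rho ,
\end{equation}
where $C$, here and below, is independent of $\Lambda$ and $j$.

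If $\Omega_\pm$ misses $\cC$, it lies between $E$ and $\cC$, and Lemma~\ref{lem:max}
applies. If $\Omega_+$ missed $\Sigma\cup\cC$, part (a) would give $|w|\le CN_j$ on
$\Omega_+$. If $\Omega_-$ missed $\Gamma_A\cup\cC$, part (b) and \eqref{Vsize} would
give $|w|\le CN_j\Lambda$ at the end of the segment. Both bounds contradict
\eqref{growth}.

Thus the quadrilateral bounded by $E$, $\Sigma$, $\cC$ and $\Gamma_A$ contains a
path with $w>0$ from $(r_j,\vt_+)$ to $\Sigma\cup\cC$, and a path with $w<0$ from
$(r_j,\vt_-)$ to $\cC\cup\Gamma_A$. They do not both end on $\cC$, where $w$ has one
sign. Their endpoints therefore alternate along the boundary, and the paths
intersect. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:inj}
The map $\se\mapsto(\delta L,w(B))$ is injective on $T^0$. Hence $\dim T^0\le2$, and
$\dim T\le3$ for a Stokes wave.
\end{cor}

\begin{proof}
Let $\se\in T^0$ with $\delta L=w(B)=0$. The boundary conditions at $B$ are then of
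the same form as at a smooth crest. So the preceding proofs show that there is no
crossing at $B$ either.

Suppose that a component $\Omega$ of $\{w\ne0\}$ meets $\Sigma$. It cannot meet
$\Gamma_A\cup\Gamma_B$, so it meets $\Gamma_0$ by Lemma~\ref{lem:max}(b) with
$E=\emptyset$. On $\Gamma_0$ the velocity $u$ is strictly increasing, because
$(\log q)_\alpha=\theta_\beta>0$ between the corners. So $w$ is monotone on
$\Gamma_0$, and $\Omega$ contains an endpoint of $\Gamma_0$. That point lies on
$\Gamma_A\cup\Gamma_B$, a contradiction. Hence $w=w_\beta=0$ on $\Sigma$. It follows
that $w\equiv0$, and then $\delta R=\delta Q=0$.
\end{proof}

\subsection{The families of Stokes waves and of extreme waves}
A solution $(\delta\theta,\delta\nu,\delta h)$ of the linearization of \eqref{nek}
gives an element of $T$ with $w=-\im(e^\omega\delta Z)$, where $\delta Z$ is the
variation of \eqref{recon}. The scaling gives an element $\se_0$ with
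$w=\im(\frac32\zeta-Ze^\omega)$ and
\begin{equation}\label{scaling}
(\delta L,\delta M,\delta\Phi,\delta S,\delta R,\delta Q)
=(L,\,2M,\,\tfrac32\Phi,\,2S,\,R,\,\tfrac32Q).
\end{equation}
This defines a linear map
\begin{equation}\label{embed}
\{\text{solutions of the linearization of \eqref{nek}}\}\oplus\mR\se_0
\longrightarrow T .
\end{equation}
It is injective. Indeed, if the image is zero, then $\delta\Phi=0$ removes the
$\se_0$ component. Next $w=0$ and symmetry give $\delta Z=0$, and
$\delta h=\delta Q=0$.

\begin{prop}\label{prop:regular}
The Stokes waves form a three-dimensional analytic manifold with tangent space $T$.
The map $\se\mapsto(\delta L,\delta M,\delta\Phi,\delta S,\delta R,\delta Q)$ is
injective on $T$, and for $\se,\se'\in T$,
\begin{equation}\label{sym}
\delta S\,\delta'L-\delta R\,\delta'M-\delta Q\,\delta'\Phi
=\delta'S\,\delta L-\delta'R\,\delta M-\delta'Q\,\delta\Phi .
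\end{equation}
\end{prop}

\begin{proof}
For $\nu>0$, the linearization of \eqref{nek} in $\theta$ is a compact perturbation
of the identity on odd $C^1$ functions. The linearization in $(\theta,\nu,h)$ thus
has index two. By \eqref{embed} and Corollary~\ref{cor:inj}, its kernel has
dimension at most two. It is therefore onto, and the first claim follows.

The waves are critical points of
$\mathcal A=\int_0^L\int_0^\eta(\frac12|\nabla\psi|^2+R-y)\dd y\dd x$ at fixed
$L,R,Q$. Along the manifold one has
$\mathrm d\mathcal A=S\dd L+M\dd R+\Phi\dd Q$, and $\mathrm d^2\mathcal A=0$ is
\eqref{sym}.

Let $N\subset T$ be the subspace where $\delta L=\delta Q=\delta R=0$. For
$\se'\in N$, linearizing $\Phi$ and \eqref{local} gives
\[
\delta'\Phi=2\int_{\Gamma_0}w'_y\dd x,\qquad
\delta'M=-2\int_{\Gamma_0}uw'_y\dd x,\qquad
\delta'S=\int_{\Gamma_B}uw'_y\dd y-(uw')(B)=\int_{\Gamma_B}\psi_{xx}w'\dd y .
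\]
By Green's formula and the Fredholm alternative, \eqref{steady} is solvable for
given $(\delta L,\delta Q,\delta R)$ if and only if
\[
\delta L\,\delta'S+\delta R\,\delta'M+\delta Q\,\delta'\Phi=0
\qquad\text{for all }\se'\in N .
\]
So $\dim T=\dim N+3-n$, where $n$ is the rank of $(\delta'S,\delta'M,\delta'\Phi)$
on $N$. Since $\dim T=3$, we have $n=\dim N$. This is the asserted injectivity.
\end{proof}

Let $\cE\subset C[0,\pi]\times(0,\infty)$ be the set of extreme waves $(\theta,h)$,
with $\theta(0):=\pi/6$. Put $\varrho=e^{-2h}$ and write \eqref{nek} with $\nu=0$ as
$\cN(\theta,\varrho)=0$. The next lemma is proved in Appendix~\ref{app:corner}.

\begin{lem}\label{lem:fredholm}
Near every extreme wave, including those with $\varrho=0$, the map $\cN$ is analytic
from $C[0,\pi]\times(-1,1)$ to $C[0,\pi]$. At the wave, $\p_\theta\cN$ is Fredholm of
index zero. All nearby zeros of $\cN$ with $\varrho>0$ belong to $\cE$.
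\end{lem}

\begin{prop}\label{prop:extreme}
The set $\cE$ is a one-dimensional analytic manifold. At each point, $T^0$ is
spanned by $\se_0$ and the tangent to $\cE$. Every component of $\cE$ is an open arc
on which $h$ is unbounded.
\end{prop}

\begin{proof}
For $(\delta\theta,\delta\varrho)$ in the kernel of $\mathrm d\cN$, both
$\delta\theta$ and $\delta W/W$ are bounded, so $\delta\omega$ is bounded. Since
$|e^\omega|\asymp r^{1/3}$, we get $\delta Z=O(r^{2/3})$ and $w=O(r)$. The same bound
holds for $\se_0$. So \eqref{embed}, with $\delta\nu=0$, takes values in $T^0$. By
Corollary~\ref{cor:inj}, the kernel of $\mathrm d\cN$ has dimension at most one. The
index is one, and the first two claims follow.

The steepness $H/L$ has no critical point on $\cE$. Otherwise, adding a multiple of
$\se_0$ to the tangent would give a nonzero $\se\in T^0$ with $\delta L=\delta H=0$.
Since $H=R-\eta_B$, this means $w(B)=0$, against Corollary~\ref{cor:inj}. Each
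component is thus an open arc parametrized by $H/L$. In the direction of increasing
steepness, $h$ stays away from zero by \eqref{ineq}, and the arc leaves every
compact subset of $\cE$. Lemma~\ref{lem:compact}(4) then forces $h\to\infty$.
\end{proof}

\section{Characteristic speeds of the modulation system}

Put $\ell=\delta L/L$. Perturbations proportional to $e^{\ii(\xi x-\mu t)}$ solve the
linearization of \eqref{whitham} at $\sigma=0$ when
\begin{equation}\label{char}
\begin{aligned}
\xi\,\delta\sigma&=-\mu\ell,&\qquad
\xi(\delta R+c\,\delta\sigma)&=\mu(\delta c+\delta\sigma),\\
\xi(\delta Q+d\,\delta\sigma)&=\mu\,\delta d,&
\xi(\delta S+2Q\,\delta\sigma)&=\mu(\delta Q+d\,\delta\sigma).
\end{aligned}
\end{equation}
The unknown is $(\delta\sigma,\se)\in\mC\times(T\otimes\mC)$, and
$(\xi,\mu)\in\mC^2\setminus\{0\}$. A number $s$ is a characteristic speed if
\eqref{char} has a nonzero solution for $(\xi,\mu)=(1,s)$. In that case
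$\delta\sigma=-s\ell$, and the other equations become
\begin{equation}\label{char2}
\delta Q=sm,\qquad\delta R=sp,\qquad\delta S=s(n+Q\ell),
\end{equation}
where
\[
m=\delta d+d\ell=\frac{\delta M}L,\qquad
p=\delta c+(c-s)\ell=\frac{\delta\Phi}L-s\ell,\qquad
n=s(m-d\ell)+Q\ell .
\]

\subsection{The system is never identically singular}

\begin{lem}\label{lem:nonsingular}
For every Stokes wave, some real number is not a characteristic speed.
\end{lem}

\begin{proof}
Suppose that \eqref{char2} has a nonzero solution $\se(s)\in T$ for every real $s$.
We apply \eqref{sym} to $\se(s)$ and $\se(s')$ with $s\ne s'$ and divide by $s-s'$.
We also apply it to $\se(s)$ and $\se_0$, using \eqref{scaling}. This gives
\begin{gather}
\ell n'+\ell'n-mp'-m'p=0,\label{iso}\\
\ell\big(-ds^2+\tfrac72Qs-2S\big)+m\big(s^2-\tfrac32cs+R\big)
+p\big(\tfrac32Q-2ds\big)=0.\label{vir}
\end{gather}
Except for one value of $s$, the equalities $\ell=m=0$ would force $p=0$, and then
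$\se(s)=0$ by Proposition~\ref{prop:regular}. We discard that value, so that
$(\ell,m)\ne0$.

By \eqref{iso}, the matrices
$\left(\begin{smallmatrix}\ell&m\\p&n\end{smallmatrix}\right)(s)$ are pairwise
orthogonal for the quadratic form $\det$. At most four of them are invertible, and
we discard these too. The others span a space of singular $2\times2$ matrices. Such
a space has a common kernel or a common image.

\emph{Common kernel.} The ratio $\ell:m$ is constant and $\ell n=mp$. If $m=0$, then
$n=(Q-sd)\ell$ vanishes for infinitely many $s$, which is absurd. So we may take
$m=1$, $\ell=a$ constant, and $p=a\big(s(1-da)+Qa\big)$. The three coefficients of
the polynomial \eqref{vir} give
\[
(1-da)(1-2da)=0,\qquad 5Qa-\tfrac72dQa^2=\tfrac32c,\qquad 2Sa=R+\tfrac32Q^2a^2 .
\]
If $a=1/d$, then $Q=cd$, against \eqref{impulse}. If $a=1/(2d)$, then
$Q=\frac{12}{13}cd$ and $S=Rd+3Q^2/(8d)$. The first inequality in \eqref{ineq} now
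gives $R\le\frac{126}{169}c^2<\frac34c^2$, which contradicts the second.

\emph{Common image.} Here $(p,n)=a(\ell,m)$ for a real constant $a$. By the
definition of $n$ we may take $\ell=s-a$ and $m=sd-Q$. Then \eqref{vir} becomes the
polynomial identity
\[
(s-a)\big(-ds^2+(\tfrac72Q-2da)s-2S+\tfrac32Qa\big)
+(sd-Q)\big(s^2-\tfrac32cs+R\big)=0 .
\]
The last factor has no real root, since $3c^2\le4R$. Setting $s=a$ therefore gives
$a=Q/d$. The coefficient of $s^2$ is then $\frac32(Q-cd)$, which is not zero by
\eqref{impulse}.
\end{proof}

\subsection{Exceptional depths}\label{sec:exceptional}
The system \eqref{char} also makes sense at an extreme wave. We call the wave
\emph{exceptional} if, for some $(\xi,\mu)\in\mC^2\setminus\{0\}$, the system has a
nonzero solution with $\se\in T^0\otimes\mC$. Let $\cK$ be the set of depths of the
exceptional waves.

\begin{prop}\label{prop:K}
For every $\kappa_0>0$, the set $\cK\cap[\kappa_0,\infty)$ is finite.
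\end{prop}

\begin{proof}
In the basis of $T^0$ given by Proposition~\ref{prop:extreme}, \eqref{char} is a
system of four bilinear equations on $\mC\mathbb P^1\times\mC\mathbb P^2$. By
elimination theory, it is solvable exactly when finitely many fixed polynomials in
its coefficients vanish. We call them the resultants. The coefficients are analytic
along $\cE$. So on each component of $\cE$, either every wave is exceptional or the
exceptional waves form a closed discrete set.

It suffices to prove that no wave with large $h$ is exceptional. Indeed,
Proposition~\ref{prop:extreme} then excludes the first alternative. The exceptional
waves with $\kappa\ge\kappa_0$ lie in a compact subset of $\cE$, by \eqref{ineq} and
Lemma~\ref{lem:compact}(4), and so there are finitely many.

\emph{Step 1. Expansion at large depth.} The extreme waves with
$0\le\varrho\le1/2$ form a compact set. Near one with $\varrho=0$,
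Lemma~\ref{lem:fredholm} and a Lyapunov--Schmidt reduction identify $\cE$ with the
part $\{\varrho>0\}$ of a finite-dimensional real-analytic set. This part has
dimension one, so it is locally a finite union of analytic half-branches. Hence for
large $h$ the set $\cE$ consists of finitely many arcs. On each of them, $\theta$ is
an analytic function of $z=\varrho^{1/j}$ near $z=0$, for some integer $j\ge1$.

Fix such an arc. The quantities $L$, $c$, $I$, $R-d=-\av Y$ and
$J:=\av{(\eta-d)^2}$ are given by surface integrals that are analytic in $\theta$.
They are therefore analytic in $z$. By \eqref{impulse}, $I>0$ at $z=0$. The velocity
on the bed tends uniformly to a constant as $h\to\infty$, so \eqref{local} gives
$R-d=c^2/2$ at $z=0$. Now freeze $L,c,I,J$ at their values for $z=0$. By
\eqref{Sid},
\begin{equation}\label{model}
d=\frac{h+I}c,\qquad Q=cd-I,\qquad R=d+\frac{c^2}2,\qquad
S=\frac{d^2}2+c^2d-\frac32J,
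\end{equation}
up to errors which, together with their $h$-derivatives, are exponentially small.
Each resultant is thus a polynomial in $h$, computed from \eqref{model}, plus an
exponentially small term. We must show that one of these polynomials is not zero.

\emph{Step 2. The frozen system.} The span of $\se_0$ and the $h$-derivative of
\eqref{model} is parametrized by $(\ell,\delta d)$:
\begin{gather*}
\delta c=\tfrac12c\ell,\qquad \delta R=\tfrac12c^2\ell+\delta d,\\
\delta Q=\tfrac12(cd-3I)\ell+c\,\delta d,\qquad
\delta S=(c^2d-3J)\ell+(d+c^2)\delta d .
\end{gather*}
If $\xi=0$, then \eqref{char} gives $\ell=\delta d=\delta\sigma=0$. Otherwise we use
\eqref{char2}. The equation for $\delta R$ gives $\delta d=-(s-c)(s-c/2)\ell$, so a
nonzero solution has $\ell\ne0$. With $\Theta=(s-c/2)\big(d-(s-c)^2\big)$, the
equations for $\delta Q$ and $\delta S$ read
\[
\Theta=-\tfrac32I,\qquad (s+c)\Theta=2Is-3J .
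\]
Hence $s=(6J-3cI)/(7I)$, which does not depend on $d$. Since $I\neq0$, the equation
$\Theta=-\frac32I$ then holds for at most one value of $d$. So the frozen resultants
do not all vanish identically.
\end{proof}

\subsection{Simplicity near the extreme waves}

\begin{prop}\label{prop:simple}
Let $\kappa\notin\cK$. For every Stokes wave of depth $\kappa$ with $\nu$ small
enough, and every real $(\xi,\mu)\ne0$, the solution space of \eqref{char} has
dimension at most one.
\end{prop}

\begin{proof}
Suppose not. Then there are waves of depth $\kappa$ with $\nu_n\to0$, and real unit
vectors $(\xi_n,\mu_n)$, for which the dimension is at least two. We can choose real
solutions $(\delta\sigma_n,\se_n)$ with
\[
w_n(A)=0,\qquad
|\delta\sigma_n|+|\delta L_n|+|\delta Q_n|+|\delta R_n|+\sup|w_n|=1 .
\]
By \eqref{ineq} and Lemma~\ref{lem:compact}, along a subsequence the waves converge
to an extreme wave. It has depth $\kappa$, by dominated convergence in
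\eqref{impulse}. We may also assume that $(\xi_n,\mu_n)$ and the four numbers
converge. By elliptic estimates we may assume that $w_n\to w$ in $C^1$ away from
$A$. Then $\delta\Phi_n$, $\delta M_n$ and $\delta S_n$ converge as well, and the
limit $(\delta\sigma,\se)\in\mR\times T$ solves \eqref{char}.

By Proposition~\ref{prop:crossing}, $w_n$ has no crossing at $A$. A crossing for $w$
would be one for $w_n$ when $n$ is large. So $w$ has none, and $\se\in T^0$.

It remains to check that the limit is not zero. Fix a small arc $E=\{r=r_0\}$. Each
component of $\{w_n\ne0\}\cap\{r<r_0\}$ misses $\Sigma$ or misses $\Gamma_A$. The
functions $V_n$ are uniformly bounded, and $V_n\ge C^{-1}\vt$ on $E$ uniformly in
$n$. Lemma~\ref{lem:max} gives
\[
\sup_{r\le r_0}|w_n|\le C\|w_n\|_{C^1(E)} .
\]
If the limit were zero, we would get $\sup|w_n|\to0$, against the normalization. So
the extreme wave is exceptional, which contradicts $\kappa\notin\cK$.
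\end{proof}

\section{The rescaled Bloch operator}

\subsection{Definition of the rescaled operator}
Fix a Stokes wave and put $D_\xi=-\ii\p_x+\xi$. Eliminating $\hat\eta$ in \eqref{lin}
shows that $-\ii\mu$ is an eigenvalue of $\cL_\xi$ if and only if
\[
\cB(\xi,\mu)=(D_\xi u-\mu)\,\fa^{-1}(uD_\xi-\mu)-e^{-\ii\xi x}Ge^{\ii\xi x}
\]
has a nontrivial kernel on periodic functions. This is a family of Fredholm
operators $H^2\to L^2$ of index zero. It is holomorphic near $(0,0)$, because in
conformal variables $G$ is a weight times the multiplier $D\tanh hD$. For real
$(\xi,\mu)$ the operator is self-adjoint and bounded below, with compact resolvent.
With $(\mathcal Rf)(x)=f(-x)$, we have
\begin{equation}\label{rev}
\cB(\xi,\mu)^*=\cB(\bar\xi,\bar\mu),\qquad
\mathcal R\,\cB(\xi,\mu)\,\mathcal R=\cB(-\xi,-\mu).
\end{equation}
Write $\cB(\vep\xi,\vep\mu)=\cB_0+\vep\cB_1+\vep^2\cB_2+O(\vep^3)$. By \eqref{rev},
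$\cB_0$ preserves parity and $\cB_1$ reverses it.

\begin{lem}\label{lem:even}
The even functions in $\ker\cB_0$ are the linear combinations of $1$ and $u$.
\end{lem}

\begin{proof}
These two functions come from adding a constant to $\phi$ and from translation.
Conversely, let $f\in\ker\cB_0$ be real and even. Its harmonic extension has an odd
periodic conjugate $w$, which vanishes on $\Gamma_A\cup\Gamma_0\cup\Gamma_B$. The
kinematic condition gives $w+u\hat\eta=0$ on $\Sigma$. The dynamic condition then
gives $w_\beta=bw$. By \eqref{picone}, $w$ is a multiple of $V=\psi_x$.
\end{proof}

Let $\Pi$ be the orthogonal projection of $L^2$ onto the span of $1$ and $u$. Then
$\Pi\cB_0=\cB_0\Pi=0$, and $\Pi\cB_1\Pi=0$ by parity. Consequently
\[
\cM(\xi,\mu;\vep)=(\vep^{-1}\Pi+1-\Pi)\,\cB(\vep\xi,\vep\mu)\,(\vep^{-1}\Pi+1-\Pi)
\]
extends holomorphically to $\vep=0$, where it equals
\begin{equation}\label{M}
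\cM(\xi,\mu)=\cB_0+\Pi\cB_1+\cB_1\Pi+\Pi\cB_2\Pi .
\end{equation}
This is a finite-rank perturbation of $\cB_0$, and
$\cM(\xi,\mu)^*=\cM(\bar\xi,\bar\mu)$. Its invertibility depends only on the ratio
$\xi:\mu$.

\subsection{Relation with the modulation system}

\begin{prop}\label{prop:kernel}
For $(\xi,\mu)\in\mC^2\setminus\{0\}$, there is an injective linear map from
$\ker\cM(\xi,\mu)$ to the solution space of \eqref{char}.
\end{prop}

\begin{proof}
Write an element of the kernel as $f_0+f_1$, with $f_0=c_1u+c_2$ and $\Pi f_1=0$. Then
\begin{equation}\label{chain}
\cB_0f_1+\cB_1f_0=0,\qquad \Pi(\cB_1f_1+\cB_2f_0)=0 .
\end{equation}
The even part of $f_1$ lies in $\ker\cB_0$, so $f_1$ is odd by Lemma~\ref{lem:even}.

Put $X=\xi x-\mu t$ and $f^\vep=e^{\ii\vep X}(f_0+\vep f_1)$. Define
$\hat\eta^\vep$ by the second equation of \eqref{lin}. By \eqref{chain}, the first
equation holds up to the residual
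\begin{equation}\label{res}
g^\vep=\hat\eta^\vep_t+(u\hat\eta^\vep)_x-Gf^\vep
=e^{\ii\vep X}\big(\vep^2(\cB_1f_1+\cB_2f_0)+O(\vep^3)\big).
\end{equation}
So the terms of order $\vep$ solve the linearization of \eqref{euler} exactly. Their
surface and potential have the form
\begin{equation}\label{secular}
\ii Xc_1\eta'+\eta_1,\qquad \ii X(c_1\phi_x+c_2)+\phi_1,
\end{equation}
where $\eta_1$ is even, $\phi_1$ is odd, and both are periodic in $x$ and
independent of $t$.

A nearby Stokes wave $(\tilde\eta,\tilde\phi,\tilde R)$, boosted with speed $\sigma$,
gives the solution
\[
\tilde\eta(x-\sigma t),\qquad
\tilde\phi(x-\sigma t,y)+\sigma x-(\tilde R-R+\sigma^2/2)t
\]
of \eqref{euler}. The variations of this family are
\begin{equation}\label{variation}
\delta\eta-t\,\delta\sigma\,\eta',\qquad
\delta\phi+\delta\sigma\,(x-t\phi_x)-t\,\delta R .
\end{equation}
We write \eqref{secular} in this form by setting $\delta\sigma=\ii\mu c_1$ and
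$\delta R=\ii\mu c_2$. The resulting pair $(\delta\eta,\delta\phi)$ is a symmetric
solution of the linearized steady problem, with
\[
\delta L=-\ii\xi c_1L,\qquad \delta\Phi=(\ii\xi c_2-\delta\sigma)L .
\]
It defines an element $\se\in T\otimes\mC$, which is a complex tangent vector to the
Stokes waves by Proposition~\ref{prop:regular}. These four formulas give the first
two equations of \eqref{char}. They also show that $(\delta\sigma,\se)=0$ forces
$c_1=c_2=0$, and then $f_1=0$.

For the last two equations, let $(U,F)$ be the density and flux of mass or of
momentum, that is,
\[
\Big(\eta,\ \int_0^\eta\phi_x\dd y\Big)\qquad\text{or}\qquad
\Big(\int_0^\eta\phi_x\dd y,\ \int_0^\eta(\phi_x^2+P)\dd y\Big).
\]
If $\phi$ is harmonic and satisfies the bed and dynamic conditions, then $U_t+F_x$
equals the kinematic residual, multiplied by $1$ or by $\phi_x$ respectively. The
linearizations of $U$ and $F$ at $(\hat\eta^\vep,f^\vep)$ have the form
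\[
U^\vep=e^{\ii\vep X}\big(U_0+\vep U_1+O(\vep^2)\big),\qquad
F^\vep=e^{\ii\vep X}\big(F_0+\vep F_1+O(\vep^2)\big),
\]
with periodic coefficients, and $U^\vep_t+F^\vep_x$ equals $g^\vep$ or $ug^\vep$. We
remove the factor $e^{\ii\vep X}$ and average. By \eqref{chain} and \eqref{res}, the
right side is then $O(\vep^3)$. The terms of order $\vep^2$ give
$\xi\av{F_1}=\mu\av{U_1}$.

Finally $U_0=c_1U_x$, so the variation of $U$ along \eqref{variation} at $t=0$ is
$U_1-\ell xU_x$. This means that $U_1$ is the variation of $U$ at fixed $x/L$. Hence
$\av{U_1}=\delta\av U$, and likewise $\av{F_1}=\delta\av F$. We obtain the last two
equations of \eqref{char}.
\end{proof}

\subsection{Growth of the Morse index}

\begin{lem}\label{lem:morse}
Fix $\kappa>0$ and $j\ge1$. For every Stokes wave of depth $\kappa$ with $\nu$ small
enough, and every real $(\xi,\mu)$, the operator $\cM(\xi,\mu)$ has at least $j$
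negative eigenvalues.
\end{lem}

\begin{proof}
If $f$ is odd, then $\Pi f=0$. By \eqref{M} and Lemma~\ref{lem:compact}(2), the
quadratic form of $\cM(\xi,\mu)$ at $f$ is, in conformal variables,
\begin{equation}\label{form}
\int_{-\pi}^{\pi}b^{-1}|f_\alpha|^2\dd\alpha-(D\tanh(hD)f,f).
\end{equation}
By Lemma~\ref{lem:compact}(4), it suffices to find for each extreme wave a
$j$-dimensional space of smooth odd functions, vanishing near $\alpha=0$, on which
\eqref{form} is negative definite.

Consider on the line the dilation-invariant form
\[
2\int|\alpha||f_\alpha|^2\dd\alpha
-\frac1{2\pi}\iint\frac{|f(\alpha)-f(\alpha')|^2}{|\alpha-\alpha'|^2}
\dd\alpha\dd\alpha' .
\]
Take $f$ odd, equal to $1$ on $[1,N]$, and cut off on $[1/2,1]$ and $[N,2N]$. The
first integral is bounded in $N$ and the second is at least $C^{-1}\log N$. So the
form is negative for large $N$. The cross term between two dilates of $f$ tends to
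zero as their scales separate. Thus $j$ well separated dilates span a negative
space.

Now shrink this space towards $\alpha=0$. There $b^{-1}\le2|\alpha|$ by
Lemma~\ref{lem:compact}(3). The kernel of $D\tanh hD$ on the circle differs locally
from that of $|D|$ on the line by a smooth function, whose contribution tends to
zero. So \eqref{form} is negative definite on the shrunken space.
\end{proof}

\section{Eigenvalues of the rescaled operator and proof of Theorem \ref{thm:main}}

Let $(\cW_\tau)$ be a branch of depth $\kappa$, and let $\cM_\tau(\vt)$ be the
operator $\cM(\cos\vt,\sin\vt)$ of the wave $\cW_\tau$. For real $\vt$, denote its
eigenvalues by
\[
\Lambda_1(\tau,\vt)\le\Lambda_2(\tau,\vt)\le\cdots .
\]
They are continuous in $(\tau,\vt)$ and periodic in $\vt$. By
Lemma~\ref{lem:nonsingular} and Proposition~\ref{prop:kernel}, for each $\tau$ the
operator $\cM_\tau(\vt)$ is invertible for some $\vt$. The analytic Fredholm theorem
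then shows that
\begin{equation}\label{discrete}
\{\vt\in\mC:\ \cM_\tau(\vt)\text{ is not invertible}\}
\quad\text{is discrete for every }\tau .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\cK$ has the stated form by Proposition~\ref{prop:K}. Let $\tau_0$ be
arbitrarily large, and choose $j$ such that $\Lambda_j(\tau_0,\vt)>0$ for all real
$\vt$. By Lemma~\ref{lem:morse}, $\Lambda_j(\tau,\vt)<0$ for all real $\vt$ when
$\tau$ is large.

\emph{Part (1).} There is $\tau>\tau_0$ with $\Lambda_j(\tau,\pi/2)=0$. For this wave,
$\cM(0,1)$ is not invertible. A Lyapunov--Schmidt reduction gives a holomorphic
function $\Delta(\varsigma,\vep)$ near $(0,0)$, whose zeros are the points where
$\cM(\varsigma,1;\vep)$ is not invertible. We have $\Delta(0,0)=0$. Moreover
$\Delta(\cdot,0)\not\equiv0$ by \eqref{discrete}, and $\Delta(0,\cdot)\not\equiv0$
because $\cL_0$ has discrete spectrum.

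By Puiseux's theorem, the zero set contains a holomorphic curve
$z\mapsto(\varsigma(z),\vep(z))$ whose components vanish at $z=0$ to finite orders
$n\ge1$ and $m\ge1$. For $z\ne0$, the operator $\cB(\xi,\mu)$ is not invertible at
$\xi=\vep\varsigma$, $\mu=\vep$. After a change of parameter,
\[
\xi=z^{m+n},\qquad\mu=az^m(1+O(z)),\qquad a\ne0 .
\]
Put $\gamma=m/(m+n)\in(0,1)$. On the rays $\arg z=0$ and $\arg z=\pi/(m+n)$ the
exponent $\xi$ is real. The limiting arguments of $\mu$ on these rays differ by
$\pi\gamma$. So on at least one of them, $|\im\mu|\ge C^{-1}|\xi|^\gamma$. By
\eqref{rev}, we may replace $(\xi,\mu)$ by $(\xi,\bar\mu)$ or $(-\xi,-\mu)$. For
every small real $\xi\ne0$ we thus obtain $\mu=O(|\xi|^\gamma)$ with
$\im\mu\ge C^{-1}|\xi|^\gamma$. The eigenvalue is $\lambda=-\ii\mu$.

\emph{Part (2).} Let $\kappa\notin\cK$. By Propositions~\ref{prop:simple} and
\ref{prop:kernel}, we may take $\tau_0$ so large that $\dim\ker\cM_\tau(\vt)\le1$ for
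all $\tau\ge\tau_0$ and all real $\vt$. Let $\tau_1>\tau_0$ be the first parameter at
which $\min_\vt\Lambda_j(\tau,\vt)=0$, and let the minimum be attained at $\vt_1$.

Zero is a simple eigenvalue of $\cM_{\tau_1}(\vt_1)$. Hence, for $\tau$ near
$\tau_1$, the function $\Lambda_j(\tau,\cdot)$ extends holomorphically to a fixed
complex disc around $\vt_1$. The extension is an eigenvalue of $\cM_\tau(\vt)$ and
depends continuously on $\tau$. By \eqref{discrete}, $\Lambda_j(\tau_1,\cdot)$ is not
identically zero. By Hurwitz's theorem, $\Lambda_j(\tau,\cdot)$ has a zero
$\vt(\tau)$ in the disc for all $\tau$ near $\tau_1$. If $\tau<\tau_1$, this zero is
not real, by the definition of $\tau_1$.

So for all $\tau$ in an open interval ending at $\tau_1$, the operator $\cM(1,s)$ is
not invertible at the non-real number $s=\tan\vt(\tau)$. Taking adjoints, we may
assume $\im s>0$. By Proposition~\ref{prop:kernel}, $s$ is a characteristic speed.
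By \eqref{discrete}, it is an isolated singular point of $\cM(1,\cdot)$. A
Lyapunov--Schmidt reduction and Hurwitz's theorem give $s(\xi)\to s$ as $\xi\to0$
such that $\cM(1,s(\xi);\xi)$ is not invertible. For $\xi>0$, this says that
$-\ii\xi s(\xi)$ is an eigenvalue of $\cL_\xi$. Since $\tau_0$ is arbitrarily large,
the union of these intervals is unbounded.
\end{proof}

\appendix

\section{Compactness and existence of steady waves}\label{app:steady}

We use the following theorem of Varvaruca \cite[Section 4]{Varvaruca}, which extends
one of Amick, Fraenkel and Toland \cite{AFT}. Suppose that $0\le\theta\le\pi/2$ on
$(0,\infty)$, that $\int_0^y\sin\theta>0$ for all $y>0$, and that
\begin{equation}\label{blowup}
\theta(x)=\frac1{3\pi}\int_0^\infty\log\Big|\frac{x+y}{x-y}\Big|\,
\frac{\sin\theta(y)}{\int_0^y\sin\theta}\dd y\qquad(x>0).
\end{equation}
Then $\theta\equiv\pi/6$.

\begin{proof}[Proof of Lemma~\ref{lem:compact}]
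The kernel of $K_h$ is the trace on $\Sigma$ of the Green function of $\cD$ with a
Neumann condition on $\Sigma$ and Dirichlet conditions elsewhere. It is positive.
After even reflection across $\Sigma$, Hopf's lemma applies to it at $A$ and $B$.
This gives $\theta>0$ and the signs of $\theta'$ at the endpoints. Testing
\eqref{nek} with $\sin\alpha$ gives $\nu<\tanh h$.

The positive harmonic function $\theta$ satisfies $\theta_\beta=\sin\theta/W$ on
$\Sigma$. As in \eqref{picone},
\[
\int_\Sigma\frac{\sin\theta}{\theta W}\chi^2\le\int_\cD|\nabla\chi|^2
\]
for $\chi$ vanishing near the other three sides. Take a bump centered at
$(3\alpha/4,0)$ whose radius is a small fixed multiple of $\alpha$. Since $W$ is
increasing, we get $W(\alpha)\ge C^{-1}\alpha$. The derivative bounds follow from
scaled elliptic estimates. This proves (1).

The pressure is superharmonic in the strip and vanishes on $\beta=0$. It satisfies
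$P_\beta<0$ on the bed, or $P\to+\infty$ as $\beta\to-\infty$ if $h=\infty$. So $P>0$,
and Hopf's lemma gives $q^2b=-P_\beta>0$ on the surface. The formula for $\fa$ follows
from $P_y=q\cos\theta\,P_\beta$ there. At an interior maximum of $\theta$, the
inequality $b>0$ gives $\cos\theta>0$. This proves (2).

The first assertion of (4) follows from (1) by dominated convergence. The bound
$W\ge C^{-1}\alpha$ passes to the limit, so the limit is not zero.

Now let $\theta_n$ be extreme waves and $r_n\to0$. For $\alpha\le1$, the kernel of
$K_h$ is
\begin{equation}\label{kernel}
\frac1\pi\log\Big|\frac{\alpha+\alpha'}{\alpha-\alpha'}\Big|+O(\alpha\alpha'),
\end{equation}
uniformly for $h\ge h_0$. By (1), the functions $\theta_n(r_n\cdot)$ are precompact
in $C^\infty_{\rm loc}(0,\infty)$, and every limit satisfies the hypotheses of the
quoted theorem. So $\theta_n(r_n\cdot)\to\pi/6$. This proves (3) and the uniform
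convergence in (4).
\end{proof}

\begin{prop}
For every $\kappa>0$ there is a branch of depth $\kappa$ issuing from the flat state.
\end{prop}

\begin{proof}
Add to \eqref{nek} the equation $h+I=\kappa$. Here $I$ is the series in
\eqref{impulse}, with $Y=-W^{2/3}/2$ and $2\pi/c=\int_{-\pi}^\pi W^{-1/3}\cos\theta$.
The parameter is $\nu$, and the unknowns are $h$ and an odd $C^1$ function $\theta$.
The system is analytic on the open set where $W>0$, $h>0$ and $|\theta|<\pi/2$. Its
linearization is a compact perturbation of the identity. The trivial solutions are
$(\theta,h)=(0,\kappa)$, and $I$ vanishes to second order on them. At
$\nu=\tanh\kappa$ there is a simple transversal crossing with kernel
$(\sin\alpha,0)$.

By the analytic global bifurcation theorem \cite[Theorem 9.1.1]{BT}, the local curve
extends to a continuous curve which either is a closed loop or leaves every compact
subset of the open set. Consider the cone $\{\theta\ge0\text{ on }(0,\pi),\
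h\le\kappa\}$, which contains one half of the local curve. The nontrivial solutions
in it are relatively open among all solutions, by Lemma~\ref{lem:compact}(2) and
\eqref{impulse}. The kernel at a trivial solution meets the cone only when
$\nu=\tanh\kappa$. Under these conditions the curve stays in the cone, remains
nontrivial and is not a loop \cite[Theorem 9.2.2]{BT}. By
Lemmas~\ref{lem:compact} and \ref{lem:integrals}, its part with $\nu\ge\nu_0>0$ is
relatively compact in the open set. Hence $\nu\to0$. Continuity in $C^\infty$
follows from elliptic regularity.
\end{proof}

\section{Analysis at the crest}\label{app:corner}

\begin{proof}[Proof of Lemma~\ref{lem:corner}]
Put $\rho=\sup\{\rho':w=O(r^{\rho'})\}\ge0$.

\emph{Step 1. The order $\rho$ is finite.} Otherwise $w$ and $\nabla w$ vanish to
infinite order at $A$. Extend $w$ evenly in $\alpha$, and apply Cauchy's theorem to
$\zeta^{-2n}(w_\alpha-\ii w_\beta)^2$ on a lower half-disc of radius $r_0$. This
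gives, with $C$ independent of $n$,
\[
\int_0^{r_0}\alpha^{-2n}w_\alpha^2\dd\alpha
\le\int_0^{r_0}\alpha^{-2n}w_\beta^2\dd\alpha+Cr_0^{-2n}.
\]
On $\Sigma$ we have $|w_\beta|\le C|w|/\alpha$. By Hardy's inequality, the integral
on the right is at most $Cn^{-2}$ times the one on the left. So
$\int_0^{r_0}(r_0/\alpha)^{2n}w_\alpha^2\dd\alpha$ stays bounded as $n\to\infty$.
Then $w=w_\beta=0$ on an interval of $\Sigma$, and $w\equiv0$, a contradiction.

\emph{Step 2. The limiting problem.} Let $b_*=\lim_{\alpha\to0}\alpha b$. It is $0$
at a smooth crest and $1/\sqrt3$ at an extreme one. Consider harmonic functions in
the quadrant with $w_\vt=0$ at $\vt=0$ and $w_\vt=b_*w$ at $\vt=\pi/2$. The separated
solutions are $r^{\pm a}\cos a\vt$, where
\[
-a\tan(\pi a/2)=b_* .
\]
All positive roots exceed $1$. If $b_*=0$, there is also the root $a=0$, with
solutions $1$ and $\log r$. If $b_*=1/\sqrt3$, there is instead one pair of imaginary
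roots $\pm\ii a_0$, with real solutions $\cosh(a_0\vt)\cos(a_0\log r+\text{const})$.
The angular factors form an orthogonal basis.

\emph{Step 3. Blow-up.} Choose $\epsilon>0$ so that $[\rho-\epsilon,\rho+\epsilon]$
contains no real part of a root other than possibly $\rho$. For large $t$, put
$n(t)=e^{\rho t}\max_{r=e^{-t}}|w|$. Then $\limsup_{t\to\infty}t^{-1}\log n(t)=0$.
Pick $m_j\to\infty$ with $n(m_j)\ge e^{-\epsilon m_j/2}$, and let $t_j$ maximize
$n(t)e^{-\epsilon|t-m_j|}$. Then $t_j\to\infty$ and
\[
n(t)\le n(t_j)e^{\epsilon|t-t_j|}.
\]
Put $r_j=e^{-t_j}$ and divide $w(r_j\cdot)$ by its maximum modulus on $r=1$. By
elliptic estimates, a subsequence converges in $C^1_{\rm loc}$ to a nonzero solution
of the limiting problem, bounded by $r^\rho e^{\epsilon|\log r|}$. Expanding it in
the angular basis, we find that it contains only modes whose exponent has real part
$\rho$. In particular $\rho=0$ or $\rho>1$.

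If $\se\in T^0$, then $\rho\ge1$. So $\rho>1$, and the limit is a multiple of
$r^\rho\cos\rho\vt$. If $\se\notin T^0$ and the crest is smooth, then $w(A)\ne0$ and
the claim is clear. If $\se\notin T^0$ and the crest is extreme, then $\rho\le1$, so
$\rho=0$. The limit is then a multiple of
$\cosh(a_0\vt)\cos(a_0\log r+\text{const})$, which has no zero on a suitable arc.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fredholm}]
Let $\mathcal Hg=\alpha^{-1}\int_0^\alpha g$. Then
\[
\cN(\theta,\varrho)=\theta-K_h\Big[\frac1\alpha\,
\frac{\sin\theta}{3\mathcal H\sin\theta}\Big].
\]
The operator $\mathcal H$ is bounded on $C[0,\pi]$, and $\mathcal H\sin\theta$ is
bounded below at an extreme wave. By \eqref{kernel}, the operator
$g\mapsto K_h[g/\alpha]$ is bounded on $C[0,\pi]$, its value at $0$ being
$\frac\pi2g(0)$. It is analytic in $\varrho\in(-1,1)$, because
$\tanh nh=1-2\varrho^n/(1+\varrho^n)$. So $\cN$ is analytic.

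Each of these two operators becomes compact when $g$ is first multiplied by a
continuous function vanishing at $0$. The remainder in \eqref{kernel} also
contributes a compact operator. Modulo compact operators, we may therefore freeze the
coefficients of $\p_\theta\cN$ at $\theta=\pi/6$ and obtain
\[
\chi\longmapsto\chi-\frac1{\sqrt3\,\pi}\int_0^\pi
\log\Big|\frac{\alpha+\alpha'}{\alpha-\alpha'}\Big|\,
(\chi-\mathcal H\chi)(\alpha')\,\frac{\mathrm d\alpha'}{\alpha'} .
\]
In the variable $\log(\pi/\alpha)$ this is, up to a term of rank one, the identity
minus a Wiener--Hopf operator with integrable kernel. Its symbol, computed on the
powers $\alpha^z$, is
\[
1-\frac{\tan(\pi z/2)}{\sqrt3\,(1+z)},\qquad z\in\ii\mR .
\]
The second term has modulus at most $1/\sqrt3$. So the symbol does not vanish and has
winding number zero. By Krein's theorem \cite{Krein}, such an operator is Fredholm of
index zero on the continuous functions having a limit at infinity.

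Finally, a nearby zero of $\cN$ is uniformly close to the given wave. By elliptic
estimates it is also $C^1$ close near $\alpha=\pi$. By
Lemma~\ref{lem:compact}(2) and (3), it satisfies $0<\theta<\pi/2$ on $[0,\pi)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFT} C.~J. Amick, L.~E. Fraenkel and J.~F. Toland, \emph{On the Stokes
conjecture for the wave of extreme form}, Acta Math. 148 (1982), 193--214.

\bibitem{Benjamin67} T.~B. Benjamin, \emph{Instability of periodic wavetrains in
nonlinear dispersive systems}, Proc. Roy. Soc. London A 299 (1967), 59--76.

\bibitem{Benjamin95} T.~B. Benjamin, \emph{Verification of the Benjamin--Lighthill
conjecture about steady water waves}, J. Fluid Mech. 295 (1995), 337--356.

\bibitem{BF} T.~B. Benjamin and J.~E. Feir, \emph{The disintegration of wave trains
on deep water. Part 1}, J. Fluid Mech. 27 (1967), 417--430.

\bibitem{BL} T.~B. Benjamin and M.~J. Lighthill, \emph{On cnoidal waves and bores},
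Proc. Roy. Soc. London A 224 (1954), 448--460.

\bibitem{BMP-finite} M.~Berti, A.~Maspero and P.~Ventura, \emph{Benjamin--Feir
instability of Stokes waves in finite depth}, Arch. Ration. Mech. Anal. 247 (2023);
arXiv:2204.00809.

\bibitem{BMP-critical} M.~Berti, A.~Maspero and P.~Ventura, \emph{Stokes waves at the
critical depth are modulationally unstable}, Comm. Math. Phys. 405 (2024);
arXiv:2306.13513.

\bibitem{BM} T.~J. Bridges and A.~Mielke, \emph{A proof of the Benjamin--Feir
instability}, Arch. Rational Mech. Anal. 133 (1995), 145--198.

\bibitem{BR} T.~J. Bridges and D.~J. Ratliff, \emph{Nonlinear theory for coalescing
characteristics in multiphase Whitham modulation theory}, arXiv:2005.01022; and
\emph{Reappraisal of Whitham's 1967 theory for wave-mean flow interaction in shallow
water}, arXiv:2203.04033.

\bibitem{BDT} B.~Buffoni, E.~N. Dancer and J.~F. Toland, \emph{The sub-harmonic
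bifurcation of Stokes waves}, Arch. Ration. Mech. Anal. 152 (2000), 241--271.

\bibitem{BT} B.~Buffoni and J.~F. Toland, \emph{Analytic Theory of Global
Bifurcation}, Princeton University Press, 2003.

\bibitem{BDDS} E.~Byrnes, B.~Deconinck, S.~Dyachenko and A.~Semenova,
\emph{Instabilities of finite-depth Stokes waves}, arXiv:2612.00349.

\bibitem{Convex} \emph{Convexity of extreme Stokes waves in finite depth}, preprint,
arXiv:2612.34581.

\bibitem{DMP} S.~Dyachenko, R.~Marangell and D.~E. Pelinovsky, \emph{Recurrent
bifurcations of stability spectra for steep Stokes waves in a deep fluid},
arXiv:2604.12269.

\bibitem{FS} L.~Fan and C.~Sun, \emph{Modulational stability of finite-depth Stokes
waves with constant vorticity}, arXiv:2611.05237.

\bibitem{FL} R.~L. Frank and E.~Lenzmann, \emph{Uniqueness of non-linear ground
states for fractional Laplacians in $\mathbb R$}, Acta Math. 210 (2013), 261--318.

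\bibitem{HY} V.~M. Hur and Z.~Yang, \emph{Unstable Stokes waves}, Arch. Ration. Mech.
Anal. 247 (2023); arXiv:2010.10766.

\bibitem{KN} G.~Keady and J.~Norbury, \emph{On the existence theory for irrotational
water waves}, Math. Proc. Cambridge Philos. Soc. 83 (1978), 137--157.

\bibitem{Krein} M.~G. Krein, \emph{Integral equations on a half-line with kernel
depending upon the difference of the arguments}, Amer. Math. Soc. Transl. (2) 22
(1962), 163--288.

\bibitem{LY} J.~Li and S.~Yang, \emph{Unstable spectra of near-extreme Stokes waves
across all Floquet exponents}, arXiv:2612.26626.

\bibitem{NS} H.~Q. Nguyen and W.~A. Strauss, \emph{Proof of modulational instability
of Stokes waves in deep water}, Comm. Pure Appl. Math. 76 (2023), 1035--1084.

\bibitem{Plotnikov} P.~I. Plotnikov, \emph{Nonuniqueness of solutions of the problem
of solitary waves and bifurcation of critical points of smooth functionals}, Math.
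USSR-Izv. 38 (1992), 333--357.

\bibitem{RSY} L.~M. Rodrigues, C.~Sun and Z.~Yang, \emph{Spectral instability of
finite-depth Stokes waves of arbitrary amplitude}, arXiv:2612.24996.

\bibitem{SW} C.~Sun and E.~Wahl\'en, \emph{On the spectral stability of periodic
capillary-gravity waves}, preprint, 2025.

\bibitem{Varvaruca} E.~Varvaruca, \emph{On the existence of extreme waves and the
Stokes conjecture with vorticity}, J. Differential Equations 246 (2009), 4043--4076.

\bibitem{Whitham} G.~B. Whitham, \emph{Non-linear dispersion of water waves},
J. Fluid Mech. 27 (1967), 399--412.

\end{thebibliography}
\end{document}
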